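\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\HT}{\widehat{\mathrm{HF}}{}}
\newcommand{\spec}{\mathrm{spec}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Almost quadratic growth of Hamiltonian periodic orbits]{Almost quadratic growth of periodic orbits\\ for every Hamiltonian diffeomorphism\\ of a closed symplectically aspherical manifold}
\author{Claude}
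\date{Autonomous unpublished manuscript}


\begin{document}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{abstract}
We count the periodic orbits of an arbitrary Hamiltonian diffeomorphism of a closed symplectically aspherical manifold, such as a torus. We show that the number of those with period at most $T$ grows at least like $T^2/\log T$.

\tableofcontents
\end{abstract}

\maketitle

\section*{Introduction}

This paper is about the growth rate of the number of periodic orbits of a Hamiltonian diffeomorphism, that is, about the quantitative form of the Conley conjecture.

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq 2$. We assume throughout that it is {\em symplectically aspherical}: both $[\omega]$ and $c_1(TM)$ vanish on $\pi_2(M)$. The basic example is the torus $\R^{2n}/\Z^{2n}$. A smooth function $H:\R/\Z\times M\to \R$ defines a time-dependent vector field $X_H$ by $\omega(X_H,\cdot)=-dH_t$, and the time-one map $\varphi$ of $X_H$ is called a Hamiltonian diffeomorphism. We set
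\[
P_\varphi(T):=\#\{\mbox{periodic orbits of $\varphi$ with minimal period at most $T$}\}\in \{0,1,\dots,\infty\}.
\]
Here a periodic orbit is a finite subset of $M$. It is counted once, with no regard to starting points, iterations or multiplicities.

Conley conjectured in 1984 that $P_\varphi$ is unbounded when $M$ is a torus. Under a weak non-degeneracy assumption, this was shown for all symplectically aspherical manifolds by Salamon and Zehnder \cite{sz92}. The assumption was removed by Franks and Handel \cite{fh03} for surfaces, by Hingston \cite{hin09} for tori, and by Ginzburg \cite{gin10} in general. Extensions to other classes of manifolds can be found in \cite{gg09,gg19} and in the recent work of Bai, Shelukhin, Wilkins and Xu \cite{bswx26}.

When the fixed points are isolated, the proofs of Salamon--Zehnder, Hingston and Ginzburg yield {\em one} orbit for each large prime period. Hence $P_\varphi(T)$ grows at least like $T/\log T$. To our knowledge, no better bound for all $\varphi$ has appeared in the literature in dimension larger than two. On the other hand, a twist map has a periodic orbit for each rational number in an interval, and so at least a constant times $T^2$ orbits of period at most $T$. Bounds beyond $T/\log T$ are known on surfaces \cite{fh03,lec06} and for compactly supported maps of $\R^{2n}$ \cite{vit92}; see also the survey \cite{gg15}. The problem list \cite{open26} asks whether every Hamiltonian diffeomorphism of a closed symplectic manifold either has finitely many periodic orbits or satisfies
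\begin{equation}
\label{e:question}
\liminf_{T\to\infty}\frac{\log P_\varphi(T)}{\log T}\geq 2 .
\end{equation}
We answer this question for all symplectically aspherical manifolds, with no assumption on $\varphi$.

\begin{thm*}
Let $\varphi$ be a Hamiltonian diffeomorphism of a closed symplectically aspherical manifold. Then there is $c>0$ such that
\[
P_\varphi(T)\geq c\,\frac{T^2}{\log T}
\]
for all large $T$. In particular, \eqref{e:question} holds.

More precisely, if each iterate of $\varphi$ has finitely many fixed points, then there are an integer $m\geq 2$ and a number $c'>0$ such that, for every large prime $p$, at least $c'p$ periodic orbits have a minimal period which is a multiple of $p$ and a divisor of $mp$.
\end{thm*}

We do not know whether the logarithm can be removed, and we do not treat the question on manifolds which are not symplectically aspherical.

The idea of the proof comes from the work of Abbondandolo, Macarini, Mazzucchelli and Paternain on magnetic flows. They show that high iterates of a periodic orbit are not mountain passes of the free-period action functional \cite[Theorem 2.6]{ammp17}. The reason is a conflict between two scales. Passing to the $p$-th iterate preserves the local topology of the functional and multiplies all differences of action by $p$. By a technique of Bangert \cite{ban80}, however, an iterated homotopy can be performed on one loop at a time, and then its cost is independent of $p$.

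We produce the same conflict for the Hamiltonian action functional. The homotopy to which we apply Bangert's technique is the translation of time. Translation by one unit is a symmetry of the action functional on $k$-periodic loops, and it induces an automorphism $\sigma$ of filtered Floer homology, which was studied by Polterovich and Shelukhin \cite{ps16}. The obvious homotopy from $\sigma$ to the identity moves all $k$ periods of the Hamiltonian together, and its cost is of order $k$. Instead, we switch off one period and move the others across the resulting gap one after the other. This shows that {\em $\sigma$ becomes the identity after a shift of the action by a constant which does not depend on $k$} (Proposition \ref{p:bangert}).

Now let $x$ be an $m$-periodic orbit which has non-trivial local Floer homology and does not come from a fixed point of $\varphi$. The map $\sigma$ permutes the translates of the iterate $x^p$ non-trivially. When $p$ is prime, the Smith theory for Floer homology of Seidel \cite{sei15} and Shelukhin--Zhao \cite{sz21} detects this permutation throughout an action window whose length is of order $p$. The two facts are compatible only if the critical values on one side of the level of $x^p$ follow each other at bounded distance. This is Theorem \ref{t:iterates}. Since we count critical values, degenerate orbits cause no loss.

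Section \ref{s:action} collects the tools from Floer theory, and Section \ref{s:iterates} contains the argument just described. The theorem is deduced in Section \ref{s:counting}, where the first orbit $x$ is supplied by the proof of the Conley conjecture. We need its local homology to be non-trivial with rational coefficients, and in the Appendix we verify this in the degenerate case of Hingston and Ginzburg.

Two other earlier arguments are close to ours. The strategy of opposing a uniform bound in filtered Floer homology to a growth coming from Smith theory is that of Shelukhin's work on the Hofer--Zehnder conjecture \cite{she22}. There the bound concerns the whole Floer complex and follows from the semisimplicity of quantum homology. Here no such bound is available, and we bound only the part on which $\sigma$ acts non-trivially. The comparison of different iterates of a Hamiltonian by means of continuation maps was used by G\"urel \cite{gur13} to find non-contractible orbits.

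\section{The Hamiltonian action functional}
\label{s:action}

\subsection{Definitions and basic properties}

We use the conventions of \cite{gin10}. Let $\T_k:=\R/k\Z$, where $k$ is a positive integer. For a smooth Hamiltonian $G:\T_k\times M\to\R$ we set
\[
\|G\|:=\int_0^k\max_M|G_t|\,dt .
\]
The action of a contractible loop $x:\T_k\to M$ is
\[
\A_G(x):=\int_0^kG_t(x(t))\,dt-\int_{\bar x}\omega,
\]
where $\bar x$ is any disk bounded by $x$. The critical points of $\A_G$ are the contractible $k$-periodic solutions of $\dot x=X_G(x)$, which we call the {\em orbits of $G$}. The set of critical values $\spec(G)$ is compact and nowhere dense. An interval $I=(a,b)$ is {\em admissible} for $G$ if $a,b\notin\spec(G)$.

The Conley--Zehnder index is normalized to be $n$ at a non-degenerate maximum of a $C^2$-small autonomous Hamiltonian. It differs by at most $n$ from the mean index $\Delta(x)$. The latter is defined for all orbits, depends continuously on the linearized flow, and satisfies $\Delta(x^l)=l\Delta(x)$, where $x^l$ is the $l$-th iterate of $x$. See \cite{sz92}.

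When $H$ is a Hamiltonian on $\T_1\times M$, we write $H^k$ for the same function on $\T_k\times M$. We say that $H$ has {\em isolated orbits} if every iterate of its time-one map has finitely many fixed points. In this case the $m$-periodic solutions represent finitely many free homotopy classes, for each $m$. Consequently:
\begin{itemize}
\item[($*$)] Given $m$, for every large prime $p$ the orbits of $H^{mp}$ which are $m$-periodic are exactly the $p$-th iterates of the orbits of $H^m$.
\end{itemize}
Indeed, it suffices to take $p$ larger than the orders of those classes which are torsion.

\subsection{Filtered Floer homology and the shift map}

Fix a field $\F$. If $I$ is admissible for $G$, we denote by $\HF^I_*(G)$ the Floer homology of contractible orbits with action in $I$ and coefficients in $\F$. When $G$ is degenerate it is defined through a small non-degenerate perturbation. We shall use the following standard properties, see \cite{sz92,sch00,gin10,gg10}. All intervals are understood to be admissible.

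\begin{itemize}
\item[(F1)] For $a<b<c$ there is a long exact sequence
\[
\cdots\to\HF_j^{(a,b)}(G)\to\HF_j^{(a,c)}(G)\to\HF_j^{(b,c)}(G)\to\HF_{j-1}^{(a,b)}(G)\to\cdots
\]
Moreover, $\HF_j^{\R}(G)\cong H_{j+n}(M;\F)$.

\item[(F2)] If $c\geq\int_0^k\max_M(G'_t-G_t)\,dt$, there is a continuation map
\[
\Psi_c:\HF^I(G)\to\HF^{I+c}(G').
\]
These maps commute with those of (F1) and satisfy $\Psi_{c'}\Psi_c=\Psi_{c+c'}$. When $G'=G$ the map $\Psi_c$ is induced by inclusion and projection, and we denote it by $\iota_c$. If $I=(a,b)$ and the intervals $[a,a+c]$ and $[b,b+c]$ do not meet $\spec(G)$, then $\iota_c$ is an isomorphism.

\item[(F3)] If $\HF^I_j(G)\neq0$, then $G$ has an orbit $x$ with $\A_G(x)\in I$ and $|\Delta(x)-j|\leq n$.

\item[(F4)] An isolated orbit $x$ has a local Floer homology $\HF^{\loc}_*(x;\F)$. It is computed by a finitely generated free complex over $\Z$, and it vanishes in degrees outside $[\Delta(x)-n,\Delta(x)+n]$. If $G$ has finitely many orbits and $\delta>0$ is small, then
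\[
\HF^{(c-\delta,c+\delta)}(G)=\bigoplus_{\A_G(x)=c}\HF^{\loc}(x;\F).
\]
\end{itemize}

By (F1) and (F4), if $G$ has finitely many orbits and $\HF^I_j(G)\neq0$, then $\HF_j^{\loc}(x;\F)\neq 0$ for some orbit $x$ with action in $I$. We call an isolated orbit $x$ {\em essential} if $\HF^{\loc}(x;\Q)\neq0$. By the universal coefficient theorem, the local Floer homology of an essential orbit is non-zero over every field.

The next two lemmas are well known. We prove them in the form that we need.

\begin{lem}
\label{l:transport}
Let $\{G_w\}_{w\in W}$ be a smooth family of Hamiltonians on $\T_k\times M$, parametrized by a compact simplex $W$, and let $I$ be admissible for every $G_w$. Then there are canonical isomorphisms $\tau_{w',w}:\HF^I(G_w)\to\HF^I(G_{w'})$ such that:
\begin{enumerate}
\item $\tau_{w'',w'}\,\tau_{w',w}=\tau_{w'',w}$.
\item Suppose that $\|G_v-G\|<c$ for all $v$ on some path from $w$ to $w'$, and that $I+c$ is admissible for $G$. Then $\Psi_c\,\tau_{w',w}=\Psi_c$ as maps $\HF^I(G_w)\to\HF^{I+c}(G)$.
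\item If $G_v$ is pointwise non-increasing along some path from $w$ to $w'$, then $\tau_{w',w}=\Psi_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The union of the sets $\spec(G_w)$ is compact. Hence, for small $\epsilon>0$, its distance from the endpoints of $I$ is larger than $3\epsilon$. When $\|G_w-G_{w'}\|\leq\epsilon$ we set $\tau_{w',w}:=\iota_\epsilon^{-1}\Psi_\epsilon$. By (F2), this map does not depend on the choice of such an $\epsilon$, it is the identity for $w=w'$, and (i) holds for triples of nearby parameters. Thus the spaces $\HF^I(G_w)$ form a local system on $W$. Since $W$ is simply connected, parallel transport defines $\tau_{w',w}$ for all pairs, and (i) holds.

By subdividing the path, it is enough to check (ii) and (iii) for nearby parameters. In (ii) we may assume that $\|G_v-G\|\leq c-\epsilon$ along the path, and then
\[
\Psi_c\,\tau_{w',w}=\Psi_{c-\epsilon}\,\iota_\epsilon\,\tau_{w',w}=\Psi_{c-\epsilon}\Psi_\epsilon=\Psi_c .
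\]
Statement (iii) follows from $\iota_\epsilon\Psi_0=\Psi_\epsilon$.
\end{proof}

For $s\in\R$ let $(R_sG)_t:=G_{t+s}$. The translation $x\mapsto x(\cdot+s)$ maps the orbits of $G$ to those of $R_sG$ and preserves action and index. If we translate the almost complex structure and the orientation data as well, it identifies the two Floer complexes. We obtain isomorphisms
\[
R_s:\HF^I(G)\to\HF^I(R_sG),
\]
which commute with the maps of (F1) and (F2) and satisfy $R_sR_{s'}=R_{s+s'}$.

\begin{lem}
\label{l:rotation}
The isomorphism $\tau_{1,0}$ associated with the family $\{R_sG\}_{s\in[0,1]}$ is $R_1$.
\end{lem}

\begin{proof}
Since translations commute with continuation maps, we may assume that $G$ is non-degenerate, and it suffices to show that $\tau_{s,0}=R_s$ for small $s$. Let $J$ be a regular almost complex structure for $G$. Join $(G,J)$ to its translate by $s$ through the translates by $\beta(r)s$, $r\in \R$, where $\beta$ is a fixed cut-off function going from $0$ to $1$. For $s=0$, the solutions of index zero of the continuation equation are the constant cylinders over the orbits, and they are regular. By Floer compactness and the implicit function theorem, for small $s$ the only solutions of index zero are the deformations of these cylinders. So the continuation map sends each generator $x$ to $x(\cdot+s)$, with the orientation determined by continuity in $s$. This is the map $R_s$.
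\end{proof}

If $H$ is 1-periodic in time, then $R_1H^k=H^k$. The automorphism
\[
\sigma:=R_1:\HF^I(H^k)\to\HF^I(H^k)
\]
is the {\em shift map}, see \cite{ps16}. We also write $\sigma x:=x(\cdot+1)$ for an orbit $x$ of $H^k$. Notice that $\sigma x=x$ if and only if $x(0)$ is a fixed point of the time-one map of $H$.

\subsection{The Tate homology of a prime iterate}
\label{s:tate}

Let $H$ be 1-periodic with isolated orbits. Fix $m$, let $p$ be an odd prime for which ($*$) holds, and take $k=mp$ and $\F=\F_p$. Translation of time by $m$ generates an action of $\Z/p$ on $k$-periodic loops. The corresponding equivariant Floer theory was constructed by Shelukhin and Zhao \cite{sz21}, who extended the case $p=2$ of Seidel \cite{sei15}; see also \cite{she22}. We recall what we need about its Tate version $\HT^I(H^k)$. The references use cohomology, and we pass to the dual complexes.

One replaces $H$ by a small 1-periodic perturbation whose $k$-th iterate is non-degenerate, and chooses a $\Z/p$-equivariant family of $k$-periodic almost complex structures parametrized by $S^\infty$. Let $\CF^I$ be the Floer complex of the perturbation, with differential $\partial$.

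\begin{itemize}
\item[(T1)] $\HT^I(H^k)$ is the homology of the graded space $\bigoplus_{i\in\Z}\CF^I\otimes e_i$, where $\deg e_i=i$, with respect to a differential which equals $\pm\partial\otimes\id$ up to terms that lower $i$. Different choices of the auxiliary data are related by canonical continuation isomorphisms. On chains, these equal the ordinary continuation maps up to terms that lower $i$. There are long exact sequences as in (F1).

\item[(T2)] For small $\delta>0$ we have
\[
\HT^{(c-\delta,c+\delta)}(H^k)=\bigoplus_O\HT^{\loc}(O),
\]
where $O$ runs over the $\Z/p$-orbits in the set of orbits of $H^k$ with action $c$. The summand $\HT^{\loc}(O)$ is generated by the perturbed orbits near $O$, and it is preserved by the continuation isomorphisms.

\item[(T3)] If $O$ has $p$ elements, then $\HT^{\loc}(O)=0$. If $O=\{x^p\}$, where $x$ is an orbit of $H^m$, then up to regrading
\[
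\HT^{\loc}(O)\cong\bigoplus_{i\in\Z}\HF^{\loc}(x;\F_p)\otimes e_i .
\]
\end{itemize}

The splitting (T2) holds for the same reason as (F4): trajectories of small energy stay close to a single orbit. The first part of (T3) is the vanishing of the Tate homology of free modules. The second part is the local form of the product isomorphism of \cite{sz21}.

Translation by $1$ commutes with translation by $m$. It therefore maps a set of auxiliary data to another one, and identifies the two complexes by $R_1\otimes\id$. Composing with the continuation isomorphism, we obtain an automorphism
\[
\hat\sigma:\HT^I(H^k)\to\HT^I(H^k).
\]
By construction, $\hat\sigma$ commutes with the long exact sequences, and it maps the summand $\HT^{\loc}(O)$ in (T2) onto $\HT^{\loc}(\sigma O)$.

\begin{lem}
\label{l:unipotent}
If $\sigma$ is the identity on $\HF^I(H^k)$, then $\hat\sigma^{p^r}$ is the identity on $\HT^I(H^k)$ for some $r\geq 1$.
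\end{lem}

\begin{proof}
Filter the complex in (T1) by $i$. Since $\CF^I$ is finite-dimensional, in each total degree this filtration has at most $N$ steps, for some $N$ independent of the degree. The first page of the associated spectral sequence is $\bigoplus_i\HF^I(H^k)\otimes e_i$, and $\hat\sigma$ acts on it as $\sigma\otimes\id$, which is the identity. Hence $\hat\sigma$ is the identity on the last page, and so $(\hat\sigma-\id)^N=0$ on $\HT^I(H^k)$. As the characteristic is $p$, for $p^r\geq N$ we get $\hat\sigma^{p^r}-\id=(\hat\sigma-\id)^{p^r}=0$.
\end{proof}

\section{High iterates of non-fixed orbits do not lie between action gaps}
\label{s:iterates}

In this section $H$ is a 1-periodic Hamiltonian such that $H_t\equiv0$ for $t$ near the integers. Every Hamiltonian diffeomorphism is generated by such an $H$, as one sees by reparametrizing time.

\subsection{Moving one period at a time}

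The following statement is our substitute for Bangert's homotopy. Its point is that the constant $C$ does not depend on $k$.

\begin{prop}
\label{p:bangert}
Let $C>4\|H\|$ and $k\geq2$, and let $I$ and $I+C$ be admissible for $H^k$. Then, over any field,
\[
\sigma\,\iota_C=\iota_C:\HF^I(H^k)\to\HF^{I+C}(H^k).
\]
\end{prop}

\begin{proof}
Let $B:\R\times M\to\R$ be equal to $H$ for $t\in[0,1]$ and to $0$ for all other $t$. For $w$ in the simplex
\[
W:=\{w\in\R^{k-1}\mid 1\geq w_1\geq w_2\geq\dots\geq w_{k-1}\geq0\}
\]
we define
\[
G_w(t,\cdot):=\sum_{j=1}^{k-1}B(t-j+w_j,\cdot),\qquad t\in[0,k].
\]
The $j$-th summand is supported in the time interval $(j-w_j,j+1-w_j)$. These intervals are pairwise disjoint and contained in $(0,k)$. Thus $G_w$ is a smooth Hamiltonian on $\T_k\times M$, whose flow runs through $k-1$ periods of the flow of $H$ with some pauses in between. Its orbits are reparametrizations of those of $H^{k-1}$, and
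\[
\spec(G_w)=\spec(H^{k-1}),\qquad\forall w\in W.
\]

Consider the vertices $\mathbf 0=(0,\dots,0)$ and $\mathbf 1=(1,\dots,1)$. We join them by two paths in $W$. The first one is the segment $s\mapsto s\mathbf 1$, along which all the summands move together:
\begin{equation}
\label{e:together}
G_{s\mathbf 1}=R_sG_{\mathbf 0},\qquad\forall s\in[0,1].
\end{equation}
The second one raises first $w_1$ from $0$ to $1$, then $w_2$, and so on. While $w_j$ is being raised, the first $j-1$ summands fill the time interval $[0,j-1]$ and the last $k-1-j$ fill $[j+1,k]$. So $G_w$ agrees with $H^k$ for $t\notin[j-1,j+1]$. In $[j-1,j+1]$ the function $H^k$ consists of two translates of $B$, and $G_w$ of one. Therefore
\begin{equation}
\label{e:one_at_a_time}
\|G_w-H^k\|\leq3\|H\|\qquad\mbox{for all $w$ on the second path.}
\end{equation}
We also have $\|G_{\mathbf 0}-H^k\|=\|H\|$.

Write $C=c_1+c_2$, where $c_1>\|H\|$, $c_2>3\|H\|$, and $I':=I+c_1$ is admissible for $H^{k-1}$. Then $I'$ is admissible for every $G_w$, and Lemma \ref{l:transport} gives an isomorphism
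\[
\tau=\tau_{\mathbf 1,\mathbf 0}:\HF^{I'}(G_{\mathbf 0})\to\HF^{I'}(G_{\mathbf 1}).
\]
Let
\[
\Phi_{\mathbf 0}:\HF^{I'}(G_{\mathbf 0})\to\HF^{I+C}(H^k),\qquad
\Phi_{\mathbf 1}:\HF^{I'}(G_{\mathbf 1})\to\HF^{I+C}(H^k)
\]
be the continuation maps with shift $c_2$. By \eqref{e:together} and Lemma \ref{l:rotation}, $\tau=R_1$. By \eqref{e:one_at_a_time} and Lemma \ref{l:transport} (ii), $\Phi_{\mathbf 1}\tau=\Phi_{\mathbf 0}$. Since $R_1$ commutes with continuation maps, we find
\[
\sigma\,\Phi_{\mathbf 0}=\Phi_{\mathbf 1}R_1=\Phi_{\mathbf 1}\tau=\Phi_{\mathbf 0}.
\]
By (F2), $\iota_C$ is the composition of $\Psi_{c_1}:\HF^I(H^k)\to\HF^{I'}(G_{\mathbf 0})$ with $\Phi_{\mathbf 0}$. Hence $\sigma\,\iota_C=\iota_C$.
\end{proof}

\begin{cor}
\label{c:gaps}
Let $C>4\|H\|$, $k\geq 2$ and $a<b$. If neither $[a,a+C]$ nor $[b,b+C]$ meets $\spec(H^k)$, then $\sigma$ is the identity on $\HF^{(a,b)}(H^k)$.
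\end{cor}

\begin{proof}
In this case $\iota_C$ is an isomorphism by (F2), and $\iota_C\,\sigma=\sigma\,\iota_C=\iota_C$.
\end{proof}

\subsection{Iterated essential orbits}

We now confront Corollary \ref{c:gaps} with the behavior of an essential orbit under iteration.

\begin{thm}
\label{t:iterates}
Assume that $H$ has isolated orbits, and let $C>4\|H\|$. Let $x$ be an essential orbit of $H^m$ with $\sigma x\neq x$, and let $c$ be its action. Choose $\eta>0$ such that
\begin{equation}
\label{e:eta}
\spec(H^m)\cap[c-2\eta,c+2\eta]=\{c\}.
\end{equation}
Then, for every large prime $p$, at least one of the two intervals
\[
[pc-p\eta,pc),\qquad(pc,pc+p\eta]
\]
has the following property: for every $t$ in it, $[t,t+C]$ meets $\spec(H^{mp})$.
\end{thm}

\begin{proof}
Let $p>m$ be an odd prime for which ($*$) holds. We set $k=mp$ and use coefficients in $\F_p$. If the conclusion fails, there are numbers
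\[
pc-p\eta\leq a<pc<b\leq pc+p\eta
\]
such that $[a,a+C]$ and $[b,b+C]$ do not meet $\spec(H^k)$. By Corollary \ref{c:gaps} and Lemma \ref{l:unipotent},
\begin{equation}
\label{e:order}
\hat\sigma^{p^r}=\id\qquad\mbox{on }\HT^{(a,b)}(H^k)
\end{equation}
for some $r\geq1$.

By ($*$), an orbit of $H^k$ which is fixed by $\Z/p$ has the form $y^p$, where $y$ is an orbit of $H^m$, and its action is $p\,\A_{H^m}(y)$. By \eqref{e:eta}, the only such value in $(a,b)$ is $pc$. So $\Z/p$ acts freely on the orbits at each of the finitely many other critical levels in $(a,b)$. By (T2) and (T3), the Tate homology of a small interval around any of these levels vanishes. The long exact sequences then give, for small $\delta>0$,
\[
\HT^{(a,pc-\delta)}(H^k)=0,\qquad\HT^{(pc+\delta,b)}(H^k)=0,
\]
and hence isomorphisms
\[
\HT^{(a,b)}(H^k)\stackrel{\cong}{\longleftarrow}\HT^{(a,pc+\delta)}(H^k)\stackrel{\cong}{\longrightarrow}\HT^{(pc-\delta,pc+\delta)}(H^k).
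\]
They commute with $\hat\sigma$, so \eqref{e:order} holds on the last space as well.

Let $d$ be the minimal positive integer such that $\sigma^dx=x$. Then $d\geq2$, and $d$ divides $m$. By (T2), the last space contains the direct sum
\[
\bigoplus_{j\in\Z/d}V_j,\qquad V_j:=\HT^{\loc}\bigl(\{(\sigma^jx)^p\}\bigr),
\]
and $\hat\sigma(V_j)=V_{j+1}$. Since $x$ is essential, $\HF^{\loc}(x;\F_p)\neq0$, and so $V_0\neq0$ by (T3). The identity map $\hat\sigma^{p^r}$ sends $V_0$ onto $V_{p^r}$, so $d$ divides $p^r$. This is impossible, because $2\leq d\leq m<p$.
\end{proof}

\begin{cor}
\label{c:linear}
Under the assumptions of Theorem \ref{t:iterates}, for every large prime $p$ the time-one map $\varphi$ of $H$ has at least $\lfloor p\eta/(2C)\rfloor$ periodic orbits whose minimal period is a multiple of $p$ and a divisor of $mp$.
\end{cor}

\begin{proof}
We may assume that $p\eta\geq C$. We apply Theorem \ref{t:iterates} either to the numbers $t=pc-2iC$ or to the numbers $t=pc+2iC$, where $1\leq i\leq\lfloor p\eta/(2C)\rfloor$. The intervals $[t,t+C]$ are pairwise disjoint and contained in $[pc-2p\eta,pc+2p\eta]\setminus\{pc\}$. Each of them contains the action of an orbit $y_i$ of $H^{mp}$.

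By ($*$) and \eqref{e:eta}, $y_i$ is not $m$-periodic. So the minimal period of the point $y_i(0)$ under $\varphi$ divides $mp$ but not $m$, and it is therefore a multiple of $p$. If $y_i(0)$ and $y_j(0)$ lie on the same periodic orbit of $\varphi$, then $y_j=\sigma^ly_i$ for some $l$. The two actions then agree, and $i=j$.
\end{proof}

\begin{rem}
Linear growth in $p$ is what one finds in the simplest example. Suppose that $M$ is a surface and that $x$ is an elliptic orbit of period two, around which $\varphi^2$ is an integrable twist map. The points of period $2p$ near $x$ fill invariant circles, one for each fraction with denominator $p$ in the range of the rotation number. Their number is of order $p$, and the actions of consecutive circles differ by a bounded amount.
\end{rem}

\section{The counting argument}
\label{s:counting}

\subsection{An essential orbit which is not fixed}

To apply Corollary \ref{c:linear} we need one orbit to start from. The following statement is what the proof of the Conley conjecture in \cite{sz92,hin09,gin10} gives when it is run with rational coefficients.

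\begin{prop}
\label{p:seed}
If the 1-periodic Hamiltonian $H$ has isolated orbits, then for some $m\geq2$ there is an essential orbit $x$ of $H^m$ with $\sigma x\neq x$.
\end{prop}

\begin{proof}
Let $l$ be a prime which is so large that ($*$) holds with $m=1$ and $p=l$, and that $l|\Delta(z)|>2n$ for every orbit $z$ of $H$ with $\Delta(z)\neq0$. Over $\Q$ we have $\HF^{\R}_n(H^l)\cong H_{2n}(M;\Q)\neq0$. So $H^l$ has an orbit $y$ with $\HF_n^{\loc}(y;\Q)\neq0$, and $0\leq\Delta(y)\leq2n$ by (F4). If $\sigma y\neq y$, we take $m=l$ and $x=y$.

Otherwise $y=z^l$ for an orbit $z$ of $H$, and the choice of $l$ forces $\Delta(y)=l\Delta(z)=0$. After rescaling time, $y$ is an orbit of the 1-periodic Hamiltonian $lH_{lt}$ which satisfies the assumptions of Proposition \ref{p:sdm} in the Appendix. Going back to the original time, we obtain for some $k$ an essential orbit $x$ of $H^{kl}$ with $\sigma^lx\neq x$. In particular $\sigma x\neq x$, and we take $m=kl$.
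\end{proof}

\subsection{The proof of the theorem}

If some iterate of $\varphi$ has infinitely many fixed points, then $P_\varphi(T)=\infty$ for large $T$ and there is nothing to prove. Otherwise, we generate $\varphi$ by a Hamiltonian $H$ which vanishes for $t$ near the integers, and $H$ has isolated orbits.

Let $m$ and $x$ be given by Proposition \ref{p:seed}. By Corollary \ref{c:linear}, there are $c'>0$ and $p_0>m$ such that for every prime $p\geq p_0$ at least $c'p$ periodic orbits of $\varphi$ have a minimal period which is a multiple of $p$ and a divisor of $mp$. This is the second assertion of the theorem.

Since $p$ is the largest prime factor of such a period, different primes give different orbits. Therefore, for $T\geq 2mp_0$,
\[
P_\varphi(T)\geq\sum_{\substack{T/(2m)<p\leq T/m\\ p\ \mathrm{prime}}}c'p\ \geq\ \frac{c'T}{2m}\cdot\#\Bigl\{p\mbox{ prime}\ \Big|\ \frac{T}{2m}<p\leq\frac Tm\Bigr\}.
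\]
By the prime number theorem, the last cardinality is asymptotic to $T/(2m\log T)$. So the first assertion holds with any positive $c<c'/(4m^2)$. \qed

\appendix
\section{Symplectically degenerate maxima with rational coefficients}

An isolated orbit with zero mean index and non-trivial local Floer homology in degree $n$ is called a symplectically degenerate maximum. That such an orbit forces further periodic orbits is due to Hingston \cite{hin09} and Ginzburg \cite{gin10}. The homological statement in \cite{gin10} is formulated over $\F_2$, while we need an orbit whose local homology survives modulo all large primes. We therefore include a proof over $\Q$. It follows Ginzburg's method of comparison with radial Hamiltonians.

\begin{prop}
\label{p:sdm}
Let $H$ be a 1-periodic Hamiltonian with isolated orbits. Assume that it has an orbit $y$ with $\Delta(y)=0$ and $\HF_n^{\loc}(y;\Q)\neq0$. Then for every large prime $k$ there is an essential orbit $x$ of $H^k$ with $\sigma x\neq x$.
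\end{prop}

\begin{proof}
By the universal coefficient theorem, $\HF^{\loc}_n(y;\F_2)\neq0$. The geometric characterization of symplectically degenerate maxima (see \cite[Section 4]{gin10} and \cite[Section 5]{gg10}) then gives the following. There is a 1-periodic Hamiltonian $K$, whose flow differs from that of $H$ by a contractible loop of Hamiltonian diffeomorphisms, such that $z:=y(0)$ is a strict maximum point of every $K_t$ on a fixed neighborhood of $z$. The loop identifies the orbits of $H^k$ and $K^k$, together with their mean indices and local Floer homologies. So we may work with $K$.

After subtracting a function of $t$ we have $K_t(z)=0$. We choose Darboux coordinates $\zeta$ centered at $z$, set $\rho:=\pi|\zeta|^2$, and fix $R>0$ such that
\[
K_t<0\quad\mbox{on }\{0<\rho\leq R\},\qquad\forall t.
\]
All homology groups below have rational coefficients.

\medskip

\noindent{\em Step 1: A radial Hamiltonian above $K$.} We choose a smooth function $h:[0,R]\to\R$ such that:
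\begin{enumerate}
\item $h(0)=h'(0)=0$, and $h''<0$ on $(0,R/2]$;
\item $h$ is a positive constant near $R$, and $h$ and $h'$ have no common zero in $(0,R]$;
\item the function $F:=h(\rho)$, extended to $M$ by the constant $h(R)$, satisfies $F\geq K_t$ for all $t$.
\end{enumerate}
To find it, notice that $\mu(r):=\min\{-K_t(q)\mid t\in\T_1,\ r\leq\rho(q)\leq R\}$ is positive and non-decreasing on $(0,R]$. Take first a smooth $h$ with $h(0)=h'(0)=0$ and $0<-h''\leq\mu/R^2$ on $(0,R]$. Then $h\geq-\mu$. Now increase $h$ on $(R/2,R]$, so that it crosses zero once, transversally, and ends at a large constant.

The orbits of $F^k$ in the ball are $z$ and the solutions on the spheres where $kh'(\rho)\in\Z$. Their action and mean index are
\begin{equation}
\label{e:radial}
\A=k\,\alpha(\rho),\quad\mbox{where }\alpha(\rho):=h(\rho)-\rho h'(\rho),\qquad\Delta=-2nk\,h'(\rho).
\end{equation}
The constant orbits outside the ball obey the same formulas with $\rho=R$. By (i), $\alpha(0)=0$ and $\alpha$ is strictly increasing on $[0,R/2]$. By (ii), there is $\eta>0$ such that
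\begin{equation}
\label{e:outer}
\rho\in[R/2,R],\quad|\alpha(\rho)|\leq\eta\qquad\Longrightarrow\qquad|h'(\rho)|\geq\eta .
\end{equation}
We take $\eta$ so small that $\spec(K)\cap(0,\eta]=\varnothing$.

Fix $\rho_0\in(0,R/2)$ with $\alpha(\rho_0)<\eta/2$. Let $g$ be a smooth function which equals $h$ on $[\rho_0,R]$, is concave on $[0,R/2]$, and satisfies $g'\leq h'$ and $g'(0)<0$. In particular $g(0)\geq0$. Let $G:=g(\rho)$, extended in the same way as $F$. From now on $k$ is a prime for which ($*$) holds with $m=1$ and $p=k$, and such that
\begin{equation}
\label{e:large}
2nk\min\{\eta,|g'(0)|\}>2n+1 .
\end{equation}
We choose $b\in(k\eta/2,k\eta)$ and a small $\delta\in(0,k\eta/2)$ such that $b$ and $\pm\delta$ lie outside $\spec(F^k)\cup\spec(K^k)$. How small $\delta$ must be is specified in Step 3.

\medskip

\noindent{\em Step 2: $\HF_n^{(-\delta,b)}(F^k)=0$.} The linear homotopy from $F$ to $G$ is constant outside $\{\rho\leq\rho_0\}$. On $[0,\rho_0]$ its profiles are concave and are non-negative at $0$. By \eqref{e:radial}, applied to these profiles, the orbits in this region have action in $[0,k\alpha(\rho_0)]\subset(-\delta,b)$. So $(-\delta,b)$ is admissible along the homotopy, and by Lemma \ref{l:transport} we may replace $F$ by $G$. On $[0,R/2]$ we have $g'\leq g'(0)<0$. Together with \eqref{e:outer} and \eqref{e:large}, this shows that every orbit of $G^k$ with action in $(-\delta,b)$ has $|\Delta|>2n$. The claim follows from (F3).

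\medskip

\noindent{\em Step 3: The map $\Psi_0:\HF_n^{(-\delta,\delta)}(F^k)\to\HF_n^{(-\delta,\delta)}(K^k)$ is non-zero.} Choose $\rho_1\in(0,\rho_0)$ with $k|h'|<1/2$ on $[0,\rho_1]$. Let $\beta\geq0$ be a smooth function supported in $[0,\rho_1)$ with $\beta(\rho)=\rho$ near $0$. For small $\epsilon>0$ we have
\[
-1<k(h'-s\epsilon\beta')<0\quad\mbox{on }(0,\rho_1],\qquad\forall s\in[0,1].
\]
So the $k$-th iterates of the Hamiltonians $F-s\epsilon\beta(\rho)$ all have the same orbits, with the same actions. Set $F_\epsilon:=F-\epsilon\beta(\rho)$. By Lemma \ref{l:transport} (iii), the map
\begin{equation}
\label{e:first}
\Psi_0:\HF^{(-\delta,\delta)}(F^k)\to\HF^{(-\delta,\delta)}(F_\epsilon^k)
\end{equation}
is an isomorphism. The point $z$ is a non-degenerate orbit of $F^k_\epsilon$ with index $n$.

For small $\epsilon$, the point $z$ is also a non-degenerate orbit of index $n$ for the $k$-th iterate of $K_\epsilon:=K-\epsilon\beta(\rho)$. Indeed, the quadratic part of $K_\epsilon$ at $z$ is $Q_t-\epsilon\rho$, where $Q_t\leq0$ generates a linear flow with zero mean index. This family is strictly monotone in $\epsilon$, so the values of $\epsilon$ for which $z$ is degenerate are isolated. By the monotonicity of the index and the inequality $Q_t-\epsilon\rho\leq-\epsilon\rho$, the index is at least $n$. By the continuity of the mean index, it is smaller than $n+1$.

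Let $L\leq K_\epsilon^k$ be a Hamiltonian on $\T_k\times M$ which equals $K^k_\epsilon$ near $z$ and is generic elsewhere. Then $L$ is non-degenerate, and $z$ is its only orbit with zero action. We require that $\delta<k\alpha(\rho_1)$ and that $\spec(L)\cap[-\delta,\delta]=\{0\}$. Then $\HF^{(-\delta,\delta)}(L)=\Q z$.

By \eqref{e:radial}, \eqref{e:outer} and \eqref{e:large}, all orbits of $F_\epsilon^k$ other than $z$ with action in $[-\delta,\delta]$ have $|\Delta|>2n+1$. Let $F'\geq F^k_\epsilon$ be a small non-degenerate perturbation which equals $F_\epsilon^k$ near $z$. In the window $(-\delta,\delta)$, the orbit $z$ is the only generator of the complex of $F'$ in the degrees $n-1$, $n$ and $n+1$. In particular it is a cycle.

Consider a non-increasing homotopy from $F'$ to $L$ by convex combinations. Both Hamiltonians give $z$ zero action. By the energy identity, every solution of the continuation equation from $z$ to $z$ has zero energy, and so it is the constant solution. The same identity, applied to the quadratic parts of the Hamiltonians at $z$, shows that the linearized operator at this solution is injective. Its Fredholm index is zero, so the solution is regular. Hence the continuation map sends $z$ to $\pm z$, and
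\begin{equation}
\label{e:second}
\Psi_0:\HF_n^{(-\delta,\delta)}(F_\epsilon^k)\to\HF_n^{(-\delta,\delta)}(L)
\end{equation}
is non-zero. Since $F^k\geq K^k\geq L$, the composition of \eqref{e:first} and \eqref{e:second} factors through the map in the claim. The latter is therefore non-zero.

\medskip

\noindent{\em Step 4: Conclusion.} By Steps 2 and 3 and by (F2), some non-zero class in $\HF_n^{(-\delta,\delta)}(K^k)$ is mapped to zero in $\HF_n^{(-\delta,b)}(K^k)$. By (F1),
\[
\HF_{n+1}^{(\delta,b)}(K^k)\neq0 .
\]
So $K^k$ has an essential orbit $x$ with action in $(0,k\eta)$. If $\sigma x=x$, then by ($*$) $x$ is the $k$-th iterate of an orbit of $K$ with action in $(0,\eta)$. This contradicts the choice of $\eta$.
\end{proof}

\end{document}
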